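# Quantum isometry groups of all compact metric spaces and of disconnected spectral triples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goswami proved that a connected, sufficiently regular spectral triple has a universal quantum family of isometries, and that this family is a compact quantum group. We prove the same conclusion for every compact metric space, solving a problem open since 2008. We also prove Chirvasitu's conjecture that the competing definitions of an isometric action coincide, and we show that non-branching geodesic spaces have only classical isometries. For spectral triples, we replace Goswami's connectedness hypothesis by a necessary and sufficient condition.

## 1. Introduction

### Known results

The main theorem of [G09] concerns a spectral triple whose Laplacian $\mathcal L$ satisfies certain regularity conditions and is *connected*, meaning $\ker\mathcal L=\mathbb C1$. It states that the category of quantum families of smooth isometries has an initial object. This object is a compact quantum group, and it is also initial among isometric quantum group actions.

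The proof needs a state that is known in advance to be invariant, and connectedness supplies one. Later existence theorems [BG, BS] either prescribe the invariant functional or keep a hypothesis of connectedness type.

A compact metric space comes with no measure. Whether it always has a quantum isometry group was asked in [BGS] and [G15, §4]. The answer was known to be positive for:

- finite spaces [Ba];
- subsets of $\mathbb R^n$, also after reparametrising the distance [G15];
- connected Riemannian manifolds, and spaces with a uniformly distributed measure [CG];
- countable spaces [C20].

There are also competing definitions of an isometric action, due to Goswami [G15] and to Li and Quaegebeur–Sabbe (see [QS]). They agree for finite spaces [QS]. Chirvasitu [C15] proved that the first implies the second, placed a scale of Wasserstein conditions between them, and conjectured that all are equivalent.

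Finally, the quantum isometry group of a compact connected Riemannian manifold is classical [C16, GJ, G20, CG].

### New results

Let $(X,d)$ be a nonempty compact metric space and put $d_x=d(x,\cdot)$. Let $B$ be a unital C\*-algebra. For a unital \*-homomorphism $\beta:C(X)\to C(X)\otimes B=C(X,B)$, write $\beta_x(f)=\beta(f)(x)$. Call $(B,\beta)$ a **quantum family of isometries** if

$$\beta_x(f)\beta_y(g)=0\quad\text{whenever}\quad d(x,y)\notin d(\operatorname{supp}f\times\operatorname{supp}g).\tag{I}$$

For commutative $B$ this describes a continuous family of distance-preserving maps. We assume no invertibility, density condition, trace or invariant measure. A morphism $(B,\beta)\to(B',\beta')$ is a unital \*-homomorphism $\phi:B\to B'$ with $(\mathrm{id}\otimes\phi)\beta=\beta'$. A measure $\mu$ is *invariant* if $\int\beta_x(f)\,d\mu(x)=\mu(f)1$ for all $f$.

**Theorem A.** *Let $(X,d)$ be any compact metric space.*

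1. *There is a probability measure of full support that is invariant under every quantum family of isometries.*
2. *The category of these families has an initial object $(Q,\alpha)$. It is a compact quantum group of Kac type acting faithfully, and it is initial among compact quantum group actions satisfying (I).*

**Theorem B.** *Let $\beta$ be a faithful action of a compact quantum group $S$ on $C(X)$. Let $\pi_x$ be $\beta_x$ followed by the quotient map onto the reduced algebra, and let $\kappa$ be the antipode. For each $p\in[1,\infty]$, condition (I) is equivalent to each of the following.*

- **(D)** *$\kappa(\pi_x(d_y))=\pi_y(d_x)$ for all $x,y$.*
- **(Lip)** *$(\mathrm{id}\otimes\varphi)\beta$ does not increase Lipschitz constants, for every state $\varphi$ of $S$.*
- **(Lip$_p$)** *$W_p(\varphi\circ\beta_x,\varphi\circ\beta_y)\le d(x,y)$ for all $x,y$ and all states $\varphi$, where $W_p$ is the Wasserstein distance.*

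Here (D) is Goswami's definition, (Lip) is that of Li and Quaegebeur–Sabbe, and (Lip$_p$) is Chirvasitu's. So Theorem B proves the conjecture of [C15], and Theorem A solves the existence problem for all these definitions.

A geodesic space is *non-branching* if any two unit-speed minimising geodesics $[0,\ell]\to X$ that agree on an initial interval of positive length coincide.

**Theorem C.** *If $X$ is a compact non-branching geodesic space, then $Q=C(\operatorname{Iso}(X))$.*

This covers closed connected Riemannian manifolds, for which $Q$ therefore equals the object of [G09], by [GJ]. The new cases include closed connected reversible Finsler manifolds, compact Alexandrov spaces with curvature bounded below, and compact $\mathrm{RCD}(K,N)$ spaces with $1<N<\infty$. The last are non-branching by [De].

The non-branching hypothesis cannot be dropped: Huang's action [H13] of $S_4^+$ on a star with four equal legs satisfies (I). Manifolds with boundary, treated in [CG], may branch and are not all covered by Theorem C.

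For the last theorem, take a spectral triple satisfying the hypotheses of [G09] **except connectedness** (they are recalled in §8). Then $N=\ker\mathcal L$ is a finite-dimensional C\*-algebra. Call a quantum family of smooth isometries *balanced* if its restriction to $N$ preserves the trace of the left regular representation of $N$.

**Theorem D.**

1. *The category of balanced families has an initial object. It is a compact quantum group acting faithfully, and it is initial among balanced actions.*
2. *Every smooth isometric action of Kac type is balanced. If $N$ is commutative, every smooth isometric action is balanced.*
3. *Goswami's category of all compact quantum groups acting smoothly and isometrically has an initial object if and only if $N$ is commutative.*

If $N=\mathbb C1$, every family is balanced, and part 1 is the main theorem of [G09].

### Sources of ideas

The main step is Theorem A(1). It quantises the construction of Haar measure by ratios of counting numbers, due to Haar and Banach. Our packings resemble the quantum independent sets of [MR], and (I) is a continuous form of the relations in [Ba, Ei]. Using the eigenspaces of the distance kernel, once a measure is available, comes from [CG]. Obtaining the coproduct from universality follows [G09]. Geodesics were used to prove commutation in [C16].

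## 2. Preliminaries

Tensor products of C\*-algebras are minimal. An *action* of a compact quantum group $(S,\Delta)$ on $A$ is a unital \*-homomorphism $\beta:A\to A\otimes S$ such that $(\beta\otimes\mathrm{id})\beta=(\mathrm{id}\otimes\Delta)\beta$ and $\beta(A)(1\otimes S)$ is total. It is *faithful* if its coefficients generate $S$. We use the following standard facts [Wo, MV, Po].

- $S$ has a unique dense Hopf \*-subalgebra $S_0$. The Haar state $h$ is faithful on $S_0$, on the reduced algebra $S_r$, and on $S_r''$. If $\kappa^2=\mathrm{id}$ (*Kac type*), then $h$ is a trace and $\kappa$ extends to a \*-preserving anti-automorphism of $S_r$.
- An action restricts to a counital coaction of $S_0$ on a dense \*-subalgebra $A_0\subset A$.
- If $U$ is a unitary representation of $S$ on $H$ and $K$ is a compact operator on $H$, then $(\mathrm{id}\otimes h)(U^*(K\otimes1)U)$ intertwines $U$ with itself.

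If $V$ has a finite basis $(e_j)$ and $\beta(e_j)=\sum_i e_i\otimes u_{ij}$, we call $u$ the *matrix* of $\beta$ on $V$.

**Lemma 1.** *Let $\alpha:A\to A\otimes Q$ and $\Delta:Q\to Q\otimes Q$ be unital \*-homomorphisms with $(\alpha\otimes\mathrm{id})\alpha=(\mathrm{id}\otimes\Delta)\alpha$. Suppose $A$ is generated by finite-dimensional \*-closed subspaces on which $\alpha$ has unitary matrices, and the entries of these matrices generate $Q$. Then $(Q,\Delta)$ is a compact quantum group and $\alpha$ is a faithful action.*

*Proof.* We have $\Delta(u_{ij})=\sum_k u_{ik}\otimes u_{kj}$, so $\Delta$ is coassociative. The unital algebra generated by the entries is \*-closed, hence dense.

The elements $a$ with $a\otimes1\in\operatorname{span}\alpha(A)(1\otimes Q)$ form a unital algebra. It contains each basis vector, because $e_i\otimes1=\sum_j\alpha(e_j)(1\otimes u_{ij}^*)$. This gives the density condition for $\alpha$. The two density conditions for $\Delta$ follow in the same way from
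$$u_{li}\otimes1=\sum_j\Delta(u_{lj})(1\otimes u_{ij}^*),\qquad 1\otimes u_{ij}=\sum_l(u_{li}^*\otimes1)\Delta(u_{lj}).\qquad\square$$

## 3. The universal family

Let $\rho,\sigma$ be representations of $C(X)$ on the same Hilbert space, not necessarily unital. Extend them to bounded Borel functions and write $\rho(E)=\rho(1_E)$.

Let $\operatorname{supp}(\rho,\sigma)$ be the closed set of pairs $(a,b)$ such that $\rho(O)\sigma(O')\ne0$ for all open sets $O\ni a$ and $O'\ni b$. Put
$$\operatorname{Dist}(\rho,\sigma)=\{d(a,b):(a,b)\in\operatorname{supp}(\rho,\sigma)\}.$$
We have $\rho(O)\sigma(O')=0$ exactly when $\rho(C_0(O))\sigma(C_0(O'))=0$. So these notions also make sense for homomorphisms into a C\*-algebra, using any faithful representation.

**Lemma 2.**

(a) *If $E,F$ are Borel sets and $\overline E\times\overline F$ misses $\operatorname{supp}(\rho,\sigma)$, then $\rho(E)\sigma(F)=0$. Hence (I) says exactly that $\operatorname{Dist}(\beta_x,\beta_y)\subset\{d(x,y)\}$ for all $x,y$.*

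(b) *If $\beta$ satisfies (I), then*
$$\operatorname{Dist}\big((\rho\otimes\mathrm{id})\beta,(\sigma\otimes\mathrm{id})\beta\big)\subset\operatorname{Dist}(\rho,\sigma).$$

(c) *Suppose $\rho,\sigma$ are unital and $\operatorname{Dist}(\rho,\sigma)\subset[0,r]$. Then $\rho(F)\le\sigma(F^r)$ for closed $F$, where $F^r$ is the closed $r$-neighbourhood. Moreover, $\|\rho(f)-\sigma(f)\|\le r$ for real 1-Lipschitz $f$.*

*Proof.* (a) By the Lebesgue number lemma, there are finite Borel partitions of $E$ and $F$ such that each product of two pieces lies in an open rectangle $O\times O'$ with $\rho(O)\sigma(O')=0$. Sum over the pieces.

(b) Suppose the compact sets $d(\operatorname{supp}f\times\operatorname{supp}g)$ and $\operatorname{Dist}(\rho,\sigma)$ are disjoint. Take a finite Borel partition $(E_k)$ of mesh at most $\varepsilon$, and points $x_k\in E_k$. As $\varepsilon\to0$,
$$\sum_{k,l}\rho(E_k)\sigma(E_l)\otimes\beta_{x_k}(f)\beta_{x_l}(g)\longrightarrow(\rho\otimes\mathrm{id})\beta(f)\cdot(\sigma\otimes\mathrm{id})\beta(g)$$
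in norm. If $\rho(E_k)\sigma(E_l)\neq0$, then by (a) the number $d(x_k,x_l)$ is within $2\varepsilon$ of $\operatorname{Dist}(\rho,\sigma)$. For small $\varepsilon$, condition (I) then gives $\beta_{x_k}(f)\beta_{x_l}(g)=0$. So the limit is zero, which proves (b).

(c) The set $X\setminus F^r$ is an increasing union of closed sets at distance greater than $r$ from $F$. So (a) gives the first claim. For $f\ge0$ and 1-Lipschitz, it follows that $\rho(\{f\ge t+r\})\le\sigma(\{f\ge t\})$. Integrating over $t>0$ gives
$$\rho(f)-r\le\rho((f-r)_+)\le\sigma(f).$$
Now exchange $\rho$ and $\sigma$. Adding a constant removes the restriction $f\ge0$. $\square$

Let $Q$ be the universal unital C\*-algebra generated by unital \*-homomorphisms $\alpha_x:C(X)\to Q$, for $x\in X$, subject to (I). It is a quotient of a free product of copies of $C(X)$. It is nonzero, because point evaluations satisfy the relations.

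By Lemma 2(c), the map $x\mapsto\alpha_x(f)$ is continuous for Lipschitz $f$, hence for all $f\in C(X)$. We obtain a family $(Q,\alpha)$, which is initial by construction.

By Lemma 2(b), $(\alpha\otimes\mathrm{id})\alpha$ also satisfies (I). So there is a unique unital \*-homomorphism $\Delta:Q\to Q\otimes Q$ with
$$(\alpha\otimes\mathrm{id})\alpha=(\mathrm{id}\otimes\Delta)\alpha.\tag{1}$$
So far $Q$ is only a quantum semigroup.

## 4. The invariant measure

**Proposition 3.** *Every nonempty compact metric space $Z$ has a probability measure invariant under all its quantum families of isometries.*

*Proof.* **Step 1: quantum packings.** For $r>0$, an *$r$-packing* is a finite family $(\rho_i)$ of representations of $C(Z)$ on one Hilbert space, not necessarily unital, such that
$$\operatorname{Dist}(\rho_i,\rho_j)\subset[r,\infty)\qquad(i\ne j).$$
For continuous $f\ge0$ put
$$p_r(f)=\sup\Big\|\sum_i\rho_i(f)\Big\|,$$
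the supremum being over all $r$-packings.

If a Borel set $E$ has diameter less than $r$, the projections $\rho_i(E)$ are mutually orthogonal by Lemma 2(a). Partitioning $Z$ into finitely many such sets gives $p_r(1)<\infty$. A single point evaluation gives $p_r(1)\ge1$. Clearly $p_r$ is monotone, subadditive and positively homogeneous.

Let $(B,\beta)$ be a quantum family of isometries of $Z$, let $\varphi$ be a state of $B$, and put $\beta_\varphi=(\mathrm{id}\otimes\varphi)\beta$. If $(\rho_i)$ is an $r$-packing, so is $((\rho_i\otimes\mathrm{id})\beta)$, by Lemma 2(b). Since $\mathrm{id}\otimes\varphi$ is contractive,
$$p_r(\beta_\varphi f)\le p_r(f).\tag{2}$$

Next, suppose $F=\operatorname{supp}f$ and $G=\operatorname{supp}g$ are at distance at least $r$. Given $r$-packings $(\rho_i)$ and $(\sigma_j)$, the representations
$$k\mapsto\rho_i(k1_F)\otimes1,\qquad k\mapsto1\otimes\sigma_j(k1_G)$$
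together form an $r$-packing. Their sum at $f+g$ is $\sum_i\rho_i(f)\otimes1+1\otimes\sum_j\sigma_j(g)$. For positive operators, $\|a\otimes1+1\otimes b\|=\|a\|+\|b\|$. Therefore
$$p_r(f+g)=p_r(f)+p_r(g).\tag{3}$$

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and set
$$m(f)=\lim_{n\to\mathcal U}\frac{p_{1/n}(f)}{p_{1/n}(1)}.$$
Then $m$ is monotone, subadditive and positively homogeneous, and $m(1)=1$. By (3), it is additive on functions with disjoint supports.

**Step 2: $m$ is additive.** Fix $\varepsilon>0$ and cover $Z$ by balls $B(z_k,\varepsilon)$, $1\le k\le n$. Choose $M\ge n/\varepsilon$ continuous functions $\theta_j:\mathbb R\to[0,1]$ with disjoint supports in $(\varepsilon,2\varepsilon)$, each equal to $1$ on some open interval.

For each $k$ we have $\sum_jm(\theta_j\circ d_{z_k})\le1$. So one of the functions $\theta_j\circ d_{z_k}$, call it $\psi_k$, satisfies $m(\psi_k)\le\varepsilon/n$. It equals $1$ on a neighbourhood of some sphere $\{d_{z_k}=t_k\}$ with $\varepsilon<t_k<2\varepsilon$.

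Put $\chi=(1-\sum_k\psi_k)_+$. Then $m(1-\chi)\le\varepsilon$, and $\operatorname{supp}\chi$ misses all these spheres. Hence the sets
$$F_k=\big(\operatorname{supp}\chi\cap B(z_k,t_k)\big)\setminus\bigcup_{l<k}B(z_l,t_l)$$
are compact and partition $\operatorname{supp}\chi$. The functions $\chi_k=\chi1_{F_k}$ are continuous and have disjoint supports. For $f\ge0$ we thus have
$$\sum_km(f\chi_k)=m(f\chi)\le m(f)\le m(f\chi)+\varepsilon\|f\|.$$
Since $\sum_km(\chi_k)\le1$, it follows that
$$\Big|m(f)-\sum_kf(z_k)m(\chi_k)\Big|\le\varepsilon\|f\|+\sup_{d(a,b)\le2\varepsilon}|f(a)-f(b)|.$$
So $m$ is a pointwise limit of additive functionals. It is therefore integration against a probability measure.

**Step 3: invariance.** For $0\le f\le1$, inequality (2) gives $m(\beta_\varphi f)\le m(f)$. Applying this also to $1-f$ gives equality. As $\varphi$ was arbitrary, $m$ is invariant. $\square$

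This measure need not have full support, so we apply the proposition to each orbit.

**Proof of Theorem A(1).** It suffices to treat the universal family $\alpha$. Fix $x\in X$, and define a nonempty closed set $Z$ by $\ker\alpha_x=C_0(X\setminus Z)$.

If $\alpha_x(f)=0$, then (1) gives $(\alpha_x\otimes\mathrm{id})\alpha(f)=0$. Thus $(\mathrm{id}\otimes\varphi)\alpha(f)$ vanishes on $Z$ for every state $\varphi$, and so $\alpha_y(f)=0$ for $y\in Z$. Hence $\alpha$ restricts to a quantum family of isometries of $Z$. Proposition 3 gives an $\alpha$-invariant probability measure $m_x$ with support $Y\subset Z$.

We claim that $x\in Y$. Otherwise $r=d(x,Y)>0$. Choose $z\in Y$ and a continuous $f\ge0$ with $f(z)>0$ whose support has diameter less than $r$. By (I), $\alpha_x(f)\alpha_y(f)=0$ for all $y\in Y$. Integrating in $y$ gives $m_x(f)\,\alpha_x(f)=0$. Since $m_x(f)>0$, we get $\alpha_x(f)=0$. This contradicts $z\in Z$.

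For a dense sequence $(x_n)_{n\ge1}$, the measure $\mu=\sum_n2^{-n}m_{x_n}$ is therefore invariant and has full support. $\square$

## 5. Proof of Theorem A(2)

Let $H=L^2(X,\mu)$, and represent $Q$ faithfully and unitally on a Hilbert space $\mathcal K$. By invariance of $\mu$, the formula
$$U(f\otimes\xi)(x)=\alpha_x(f)\xi\qquad(f\in C(X))$$
defines an isometry $U$ of $H\otimes\mathcal K$. Let $U_{e,f}\in B(\mathcal K)$ denote its matrix entries. For continuous $f$ we have $U_{e,f}=\int\overline{e(x)}\,\alpha_x(f)\,d\mu(x)$. By continuity, $U_{e,f}$ is self-adjoint for all real $e,f\in H$.

Fix a unit vector $\xi\in\mathcal K$. Define an isometry $W:H\to H\otimes\mathcal K$ by $Wf=U(f\otimes\xi)$, and put $\Theta(K)=W^*(K\otimes1)W$.

**Step 1: a Hilbert–Schmidt bound.** Let $K$ have a real symmetric square-integrable kernel. Choose a real orthonormal eigenbasis $(e_i)$, with eigenvalues $\lambda_i$. Since the entries are self-adjoint,
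$$\sum_j\|U_{e_i,e_j}\xi\|^2=\sum_j\|U_{e_i,e_j}^*\xi\|^2=\|U^*(e_i\otimes\xi)\|^2\le1.$$
Consequently
$$\|(K\otimes1)W\|_{HS}^2=\sum_{i,j}\lambda_i^2\|U_{e_i,e_j}\xi\|^2\le\|K\|_{HS}^2.\tag{4}$$
In particular, $\Theta(K)$ has a square-integrable kernel.

**Step 2: the distance operator intertwines.** For continuous $f,g$,
$$\langle f,\Theta(K)g\rangle=\iint K(x,y)\,\langle\xi,\alpha_x(\bar f)\alpha_y(g)\xi\rangle\,d\mu(x)\,d\mu(y).\tag{5}$$
Let $t>0$ satisfy $(\mu\times\mu)\{d=t\}=0$. This excludes only countably many $t$. Let $K_t^+$ and $K_t^-$ have kernels $1_{\{d>t\}}$ and $1_{\{d<t\}}$.

By (I), the integral (5) vanishes for $K=K_t^+$ whenever $\operatorname{supp}f\times\operatorname{supp}g\subset\{d<t\}$. So the kernel of $\Theta(K_t^+)$ vanishes almost everywhere on the open set $\{d<t\}$. Likewise, the kernel of $\Theta(K_t^-)$ vanishes almost everywhere on $\{d>t\}$. By (5) and invariance of $\mu$, these two kernels add up to $1$. Hence $\Theta(K_t^+)=K_t^+$.

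Let $T$ be the operator with kernel $d$. Integrating over $t$ in (5) gives $\Theta(T)=T$. By (4),
$$\|(T\otimes1)W-WT\|_{HS}^2=\|(T\otimes1)W\|_{HS}^2-2\operatorname{Tr}(T\Theta(T))+\|T\|_{HS}^2\le0.$$
As $\xi$ was arbitrary, $U$ commutes with $T\otimes1$.

**Step 3: the group structure.** The operator $T$ maps $H$ boundedly into $C(X)$. Its eigenspaces $V_\lambda$ with $\lambda\ne0$ are therefore finite-dimensional \*-closed subspaces of $C(X)$, and their span is uniformly dense in $T(H)$. Since $\mu$ has full support, applying $T$ to probability densities concentrated near $x$ shows that $d_x$ lies in the uniform closure of $T(H)$. So the $V_\lambda$ separate points and generate $C(X)$.

Choose a real orthonormal basis $e_1,\dots,e_n$ of $V_\lambda$. By Step 2,
$$\alpha_x(e_j)=\sum_ie_i(x)u_{ij},\qquad u_{ij}=U_{e_i,e_j}=u_{ij}^*\in Q.$$
This holds at every $x$, by continuity and full support. Since $U$ is an isometry, $u^*u=1$. So $1-uu^*$ is a projection. The sum of its diagonal entries is $n-\sum_{i,j}u_{ij}^2=0$, hence $uu^*=1$.

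The entries of these matrices generate $Q$. By Lemma 1, $Q$ is a compact quantum group acting faithfully. It is of Kac type because $\kappa(u_{ij})=u_{ji}$.

Finally, let $\beta$ be an action of $(S,\Delta_S)$ satisfying (I), and let $\phi:Q\to S$ be the unique morphism of families. Both $(\phi\otimes\phi)\Delta$ and $\Delta_S\phi$ are morphisms to the family $(\beta\otimes\mathrm{id})\beta$, so they are equal. Thus $\phi$ is a morphism of quantum groups. $\square$

## 6. Proof of Theorem B

The Kac property in the next lemma is due to Huang [H16]. The state $\Psi_x$ in its proof is adapted from [G20].

**Lemma 4.** *If $S$ acts faithfully on $C(X)$, then $S$ is of Kac type and the action has an invariant probability measure of full support.*

*Proof.* Take a probability measure $\mu_0$ of full support, and put $\mu=(\mu_0\otimes h)\beta$. This measure is invariant. It is faithful on $A_0$, because $\beta$ is injective on $A_0$ and $h$ is faithful on $S_0$.

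Every element of $A_0$ lies in a finite-dimensional \*-closed subcomodule. In a real $\mu$-orthonormal basis, its matrix $u$ has self-adjoint entries and satisfies $u^*u=1$. Since $(\kappa(u_{ij}))$ is the inverse of $u$, we get
$$\kappa(u_{ij})=u_{ji}.\tag{6}$$
By faithfulness, these entries generate a dense Hopf \*-subalgebra, which must be $S_0$. So $S$ is of Kac type.

On $L^2(S,h)$, let $f\in C(X)$ act by right multiplication by $\kappa(\pi_x(f))$, and let $S_r$ act by left multiplication. These representations commute and $C(X)$ is nuclear. So
$$\Psi_x(f\otimes s)=h\big(\kappa(\pi_x(f))s\big)$$
defines a state on $C(X)\otimes S_r$. Let $\beta^r$ be the reduced action. The antipode identity gives $\Psi_x(\beta^r(f))=f(x)$ for $f\in A_0$, hence for all $f$. Thus $\beta^r$ is injective. Since $\mu_0\otimes h$ is faithful on $C(X,S_r)$, the measure $\mu$ has full support. $\square$

Put $M=S_r''$. Left multiplication by $\pi_x$ and right multiplication by $\pi_y$ commute on $L^2(M,h)$. So there is a probability measure $\nu_{x,y}$ on $X\times X$ with
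$$\int f(a)g(b)\,d\nu_{x,y}(a,b)=h(\pi_x(f)\pi_y(g))\tag{7}$$
for bounded Borel $f,g$. We introduce one more condition:
$$\|\pi_x(d_z)-\pi_y(d_z)\|\le d(x,y)\quad\text{for all }x,y,z.\tag{L}$$

**(I) ⇒ (Lip$_p$).** Strassen's theorem [St] states that probability measures $m_1,m_2$ on $X$ have a coupling carried by $\{d\le r\}$ if $m_1(F)\le m_2(F^r)$ for all closed $F$. By Lemma 2(c), it applies to $\varphi\circ\beta_x$ and $\varphi\circ\beta_y$ with $r=d(x,y)$.

**(Lip$_p$) ⇒ (Lip) ⇒ (L).** For the first implication, integrate $f(a)-f(b)$ against couplings and use $W_1\le W_p$. For the second, take $f=d_z$ and note that states determine the norm of a self-adjoint element.

**(D) ⇒ (L).** We have $\pi_x(d_z)-\pi_y(d_z)=\kappa(\pi_z(d_x-d_y))$ and $\|d_x-d_y\|\le d(x,y)$.

**(L) ⇒ (I) and (D).** Take a finite Borel partition $(E_k)$ of mesh at most $\varepsilon$, and points $z_k\in E_k$. Since $h$ is a trace, (L) gives
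$$\begin{aligned}\nu_{x,y}(d)&\le\varepsilon+\sum_kh\big(\pi_x(E_k)\pi_y(d_{z_k})\big)\\&\le\varepsilon+d(x,y)+\sum_kh\big(\pi_x(1_{E_k}d_{z_k})\big)\le d(x,y)+2\varepsilon.\end{aligned}$$
Define $(PF)(x,y)=\nu_{x,y}(F)$. We have just shown that $Pd\le d$.

Let $\mu$ be the measure from Lemma 4. By (7), $P$ is a positive unital operator on $C(X\times X)$ that preserves $\mu\times\mu$. This measure has full support, so $Pd=d$. Then $P(d^2)\ge(Pd)^2=d^2$, and the same argument gives $P(d^2)=d^2$. Thus $d$ has variance zero under $\nu_{x,y}$, that is,
$$\nu_{x,y}\text{ is carried by }\{(a,b):d(a,b)=d(x,y)\}.\tag{8}$$

Let $U$ be the unitary representation of $S$ on $L^2(\mu)$ given by $U(f\otimes s)=\beta(f)(1\otimes s)$. Let $K$ have kernel $k\circ d$, where $k$ is continuous. By (8),
$$\big\langle f,(\mathrm{id}\otimes h)(U^*(K\otimes1)U)g\big\rangle=\iint P\big((k\circ d)(\bar f\otimes g)\big)\,d\mu\,d\mu=\langle f,Kg\rangle.$$
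So $K\otimes1$ commutes with $U$. For multiplication operators we have $U(M_f\otimes1)U^*=\beta(f)$. Hence
$$\beta(f)(K\otimes1)\beta(g)=U(M_fKM_g\otimes1)U^*.$$
If $k$ vanishes on $d(\operatorname{supp}f\times\operatorname{supp}g)$, the right side is zero. The left side has the continuous kernel $k(d(x,y))\beta_x(f)\beta_y(g)$, which must then vanish everywhere. Choosing such a $k$ with $k(d(x,y))=1$ proves (I), in $S$ itself.

Now take $K=T$, the operator with kernel $d$, and pass to $S_r$. For real continuous $f,g$, the commutation relation, (6) and density give
$$\kappa(U_{f,Tg})=\kappa(U_{Tf,g})=U_{g,Tf}.$$
Written out, this says
$$\iint f(x)g(y)\big[\kappa(\pi_x(d_y))-\pi_y(d_x)\big]\,d\mu(x)\,d\mu(y)=0.$$
The bracket is continuous, so (D) follows. If $\kappa$ is bounded on $S$, the same argument proves (D) in $S$. $\square$

## 7. Proof of Theorem C

Use the notation of §6 for $S=Q$. We show that $\pi_x$ and $\pi_y$ have commuting ranges for $x\ne y$. By continuity, we may replace $y$ by nearby interior points of a geodesic from $x$ to $y$. So assume there is $z\ne y$ with
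$$d(x,z)=d(x,y)+d(y,z).$$
Let $w$ be a midpoint of $x$ and $y$. Put $\nu=\nu_{x,y}$ and $R=\operatorname{supp}\nu$. Since $h$ is a faithful trace, $R=\operatorname{supp}(\pi_x,\pi_y)$. In particular, $d(a,b)=d(x,y)$ for $(a,b)\in R$.

**Step 1: a three-point relation.** Let $v,a,b\in X$. Suppose a closed set $C$ contains no point $c$ with both $d(a,c)=d(x,v)$ and $d(c,b)=d(v,y)$. Then there are open sets $O\ni a$ and $O'\ni b$ with
$$\pi_x(O)\pi_v(C)\pi_y(O')=0.\tag{9}$$
Indeed, compactness gives $\eta>0$ and a Borel partition $C=C_1\sqcup C_2$ such that $|d(a,c)-d(x,v)|\ge\eta$ on $C_1$ and $|d(c,b)-d(v,y)|\ge\eta$ on $C_2$. Take $O,O'$ to be balls of radius $\eta/2$. Lemma 2(a) gives $\pi_x(O)\pi_v(C_1)=0$ and $\pi_v(C_2)\pi_y(O')=0$.

**Step 2: midpoints.** Let $(a,b)\in R$. By (9) with $v=z$ and $C=X$, there must be a point $c\neq b$ with $d(a,c)=d(a,b)+d(b,c)$. A fixed geodesic from $c$ to $b$, followed by any geodesic from $b$ to $a$, is minimising. By non-branching, the geodesic from $b$ to $a$ is unique.

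So each $(a,b)\in R$ has a unique midpoint $\gamma(a,b)$. The map $\gamma:R\to X$ has closed graph and is therefore continuous. By non-branching again, each of the maps
$$(a,b)\mapsto(a,\gamma(a,b)),\qquad(a,b)\mapsto(\gamma(a,b),b)$$
is injective on $R$.

**Step 3: $\pi_w$ is determined by $\pi_x$ and $\pi_y$.** By (7), the assignment $f\otimes g\mapsto\pi_x(f)\pi_y(g)$ extends to an isometry $J:L^2(R,\nu)\to L^2(M,h)$. Both $J$ and $J^*$ intertwine multiplication by $f\otimes g$ with the map $\zeta\mapsto\pi_x(f)\zeta\pi_y(g)$.

For a Borel set $C\subset X$, put $F_C=J^*\pi_w(C)$. If $C$ is closed, (9) with $v=w$ shows that $F_C$ vanishes almost everywhere outside $\gamma^{-1}(C)$. By inner regularity of $h\circ\pi_w$, the same holds for every Borel set $C$. Since $F_C+F_{X\setminus C}=1$, we get $F_C=1_C\circ\gamma$. Therefore
$$\|F_C\|_2^2=\int F_C\,d\nu=h(\pi_w(C))=\|\pi_w(C)\|_2^2.$$
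So $\pi_w(C)$ lies in the range of $J$. It follows that
$$\pi_w(k)=J(k\circ\gamma)\qquad(k\in C(X)).\tag{10}$$

**Step 4: commutation.** By (10), the identity
$$J((k\circ\gamma)F)=\pi_w(k)\,JF$$
holds for $F=(k'\circ\gamma)(1\otimes g)$. By Step 2 and Stone–Weierstrass, such functions are total in $L^2(R,\nu)$. So the identity holds for all $F$. Taking $F=f\otimes1$ gives
$$\pi_w(k)\pi_x(f)=J\big((f\otimes1)(k\circ\gamma)\big)=\pi_x(f)\pi_w(k).$$

The functions $(f\otimes1)(k\circ\gamma)$ are also total. Hence $\pi_y(g)=J(1\otimes g)$ is an $L^2$-limit of sums of products $\pi_x(f)\pi_w(k)$. These products commute with the range of $\pi_x$, so $\pi_y(g)$ does too.

Thus $Q_r$ is commutative. The dense subalgebra $Q_0\subset Q$ embeds in $Q_r$, so $Q$ is commutative. By universality, its characters are the distance-preserving self-maps of $X$. Since $X$ is compact, these form $\operatorname{Iso}(X)$. $\square$

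## 8. Proof of Theorem D

We recall the setting of [G09]. The volume form $\tau$ of $(\mathcal A^\infty,\mathcal H,D)$ is a faithful trace on the algebra generated by $\mathcal A^\infty$ and $[D,\mathcal A^\infty]$. The derivation $\partial=[D,\cdot]$ is closable for the inner products defined by $\tau$. The Laplacian $\mathcal L=-\partial^*\partial$ preserves $\mathcal A^\infty$ and has compact resolvent. Its eigenspaces $V_\lambda$ lie in $\mathcal A^\infty$ and have norm-dense span in $A$, the closure of $\mathcal A^\infty$ in $B(L^2(\tau))$. We assume nothing about $N=V_0$.

A *quantum family of smooth isometries* is a unital \*-homomorphism $\beta:A\to A\otimes B$ such that $\beta(A)(1\otimes B)$ is total and $\beta(V_\lambda)\subset V_\lambda\otimes B$ for all $\lambda$. The last condition restates Goswami's requirement that all slices of $\beta$ commute with $\mathcal L$.

Since $\tau$ is a trace, each $V_\lambda$ is \*-closed. The space $N=\{a\in\mathcal A^\infty:\partial a=0\}$ is a unital \*-subalgebra. For $n\in N$ we have
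$$\langle\partial b,\partial(na)\rangle=\langle\partial(n^*b),\partial a\rangle,$$
so $\mathcal L(na)=n\mathcal L(a)$. Taking adjoints as well, we see that every $V_\lambda$ is an $N$-bimodule.

The $\tau$-orthogonal projections $E_\lambda:A\to V_\lambda$ are bounded and of finite rank. By density, every family satisfies $(E_\lambda\otimes\mathrm{id})\beta=\beta E_\lambda$. In particular, $\beta(V_\lambda)(1\otimes B)$ is total in $V_\lambda\otimes B$.

Let $L_n$ denote left multiplication by $n$ on $N$, and put $\operatorname{tr}(n)=\operatorname{Tr}(L_n)/\dim N$. On $N$ we have $\operatorname{tr}=\tau(z\,\cdot)$ for some positive invertible $z$ in the centre of $N$. So
$$\omega=\operatorname{tr}\circ E_0=\tau(z\,\cdot)$$
is a faithful state on $A$. Fix an $\omega$-orthonormal basis of each $V_\lambda$.

**Part 1.** A balanced family preserves $\omega$. Its matrices on the $V_\lambda$ are therefore isometries with dense range, hence unitaries. Conversely, a unital \*-homomorphism with unitary matrices on all the $V_\lambda$ is a balanced family. Indeed, unitarity gives the density condition, and pairing $\beta(n)$ with $\beta(1)=1\otimes1$ gives invariance of $\operatorname{tr}$.

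Choose representatives $(B_\iota,\beta_\iota)$ of the isomorphism classes of balanced families generated by their matrix entries. These algebras are separable, so the classes form a set. Let $G\subset\prod_\iota B_\iota$ be generated by the tuples of corresponding entries.

The natural map $A\otimes G\to\prod_\iota(A\otimes B_\iota)$ is injective. Its closed range contains the image of each $V_\lambda$ under $\prod_\iota\beta_\iota$, hence the image of $A$. We obtain a balanced family $\alpha:A\to A\otimes G$, which is initial by construction.

The composite $(\alpha\otimes\mathrm{id})\alpha$ again has unitary matrices, so it determines a map $\Delta$ satisfying (1). By Lemma 1, $G$ is a compact quantum group acting faithfully. It is initial among balanced actions by the last paragraph of §5.

**Part 2.** An action $\beta$ of $S$ restricts to an action on $N$. Since $N$ is finite-dimensional, its matrix $v$ has entries in $S_0$, and $v^{-1}=(\kappa(v_{ij}))$. If $S$ is of Kac type, then $\kappa^2$ fixes these entries. If $N$ is commutative, the same follows from (6), whose proof did not use faithfulness. In either case,
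$$\sum_iv_{ij}\kappa(v_{ki})=\kappa\Big(\sum_iv_{ki}\kappa(v_{ij})\Big)=\delta_{jk}1.$$
Left multiplication by $\beta(n)$ on $N\otimes S$ equals $v(L_n\otimes1)v^{-1}$. Applying $\operatorname{Tr}\otimes\mathrm{id}$ to it gives
$$\sum_{i,j,k}(L_n)_{jk}\,v_{ij}\kappa(v_{ki})=\operatorname{Tr}(L_n)1.$$
So $\beta$ is balanced.

**Part 3.** If $N$ is commutative, parts 1 and 2 give the initial object. The converse extends Wang's non-existence theorem for finite-dimensional algebras [Wa].

Suppose $N$ is not commutative. Choose a basis of matrix units of $N$, including $e_{ij}$, $1\le i,j\le2$, from one block. For $0<q<1$, let
$$u=\begin{pmatrix}s&-qt^*\\t&s^*\end{pmatrix}$$
be the fundamental unitary of $SU_q(2)$. Recall that $\|t\|=1$, $ss^*=1-q^2t^*t$, $\kappa(s^*)=s$ and $\kappa(t^*)=-q^{-1}t^*$. Put
$$w=\sum_{i,j\le2}e_{ij}\otimes u_{ij}+(1-e_{11}-e_{22})\otimes1,\qquad\beta_q(a)=w(a\otimes1)w^*.$$
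Since $w$ is a unitary representation, $\beta_q$ is a counital coaction. It preserves each $V_\lambda$, because $V_\lambda$ is an $N$-bimodule. Its matrices are invertible, which gives the density condition. So $\beta_q$ is a smooth isometric action.

Let $v_q$ be its matrix on $N$. The coefficient of $e_{22}$ in $\beta_q(e_{21})$ is $s^*t^*$. Hence $v_q^{-1}$ has the entry $\kappa(s^*t^*)=-q^{-1}t^*s$, and
$$\|v_q^{-1}\|\ge q^{-1}\|t^*s\|\ge q^{-1}\sqrt{1-q^2}.$$
An initial action would have an invertible matrix $v$ on $N$, which is mapped to each $v_q$ by a unital \*-homomorphism. Then $\|v_q^{-1}\|\le\|v^{-1}\|$ for all $q$. This is impossible as $q\to0$. $\square$
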